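\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{\sc Theorem}
\newtheorem{claim}{\sc Claim}[theorem]
\newcommand{\proof}{\noindent{\sc Proof. }}
\newcommand{\fin}{$\Box$\par\medskip}
\newcommand{\rest}{\mathord{\restriction}}
\newcommand{\dom}{\mathop{\rm dom}}
\newcommand{\se}{\subseteq}
\newcommand{\F}{{\cal F}}
\newcommand{\C}{{\cal C}}
\newcommand{\Z}{{\cal Z}}

\title{A Universal Aronszajn Tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An Aronszajn tree is {\em universal} if it contains an isomorphic copy of
every Aronszajn tree. Under Martin's axiom there is known to be no such
tree, even if copies are replaced by strictly increasing maps. We show that
the existence of a universal Aronszajn tree is consistent with ZFC, and
hence independent of it. No large cardinals are used.

\medskip\noindent
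{\em Mathematics Subject Classification.} Primary 03E35;
Secondary 03E05, 03C75.
\end{abstract}

A universal Aronszajn tree is one which contains all the others. To be
precise, call a map $f$ between trees an {\em embedding} if
$s\le t\iff f(s)\le f(t)$. (It need not preserve levels.) An Aronszajn tree
$U$ is {\em universal} if every Aronszajn tree embeds in $U$. It is
{\em maximal} if every Aronszajn tree has a strictly increasing map into
$U$. A maximal tree does for Aronszajn trees what the canary tree of Mekler
and Shelah (\cite{MS}, see also \cite{HR}) does for stationary sets: if any
Aronszajn tree acquires an uncountable branch in an extension of the
universe, then so does $U$.

We will prove that if ZFC is consistent, then it is consistent that there is
a universal Aronszajn tree (Theorem~\ref{main}).

The search for largest trees without uncountable branches goes back to the
work of Mekler and V\"a\"an\"anen (\cite{MV}). Todor\v{c}evi\'c showed that
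${\rm MA}(\aleph_1)$ rules out a maximal Aronszajn tree (\cite{T2}).
D\v{z}amonja and Shelah extended this to {\em wide} Aronszajn trees, in
which levels of size $\aleph_1$ are allowed (\cite{DS}). On the positive
side, Abraham and Shelah obtained an Aronszajn tree into which all others
embed after restriction to a club of levels (\cite{AS1}). Starting from a
weakly compact cardinal, Ben-Neria, Magidor and V\"a\"an\"anen obtained
maximal wide trees (\cite{BMV}), and Kivim\"aki obtained a universal wide
tree of size $\aleph_1$ (\cite{K}). As far as I know, the question for
Aronszajn trees proper has been open, even for maximality and even with large
cardinals.

From now on a {\em tree} is a subset $T$ of ${}^{<\omega_1}\omega$ which is
closed under initial segments and whose levels $T_\alpha$ are countable and
nonempty. A {\em branch} is a function from $\omega_1$ to $\omega$ whose
proper initial segments all lie in $T$. Nothing is lost by this convention.
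Given an abstract Aronszajn tree, number each level by integers and send a
node to the sequence of numbers of the nodes below or equal to it. This
embeds it in a tree with no branch. We write $\ell(s)$ for the length of $s$
and $\Delta(s,t)$ for the length of the longest common initial segment of $s$
and $t$. So $\Delta(s,s)=\ell(s)$.

The difficulty in the problem is that $U$ has to absorb trees which are built
from $U$. The simplest instance is the following.

\begin{theorem}\label{contract}
If $U$ is maximal, then there is a map $g\colon U\to U$ which preserves order
and levels and has $\Delta(g(s),g(t))>\Delta(s,t)$ for all incomparable $s,t$.
Any such map has only countably many fixed points.
\end{theorem}

\proof For $t\in U$ let $t'$ have the same length as $t$, with
$t'(\xi+1)=t(\xi)$ and with value $0$ at $0$ and at limits. The nodes $t'$
form an Aronszajn tree. Let $h$ map it into $U$ in a strictly increasing way,
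and put $g(t)=h(t')\rest\ell(t)$. For incomparable $s,t$ we have
$\Delta(g(s),g(t))\ge\Delta(s',t')>\Delta(s,t)$. The fixed points of any such
$g$ are pairwise comparable, so there are only countably many. \fin

So a generic map must not send a node $s$ to a node from which $s$ can be
computed, and it must avoid longer cycles of the same kind. In a wide tree
there are uncountably many possible values on a level. Here there are only
countably many, and the predecessors of $s$ may imitate each of them in turn.

As in \cite{MS}, we first force the tree and then add the maps one at a time.
Our tree contains $\aleph_2$ independent Suslin trees, and each map uses up
one of them. Several ingredients are borrowed. Maps between the cones of a
free Suslin tree were forced, with countable conditions, by Krueger and
Stejskalov\'a (\cite{KS}). Matrices of models as side conditions are due to
Todor\v{c}evi\'c (\cite{T1}). The use of open sets of countable models was
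suggested by Moore's set mapping reflection (\cite{Mo}). The compactness
argument in Claim~\ref{amalg} is a variant of the one used to specialize
trees (\cite{BMR}).

\section{The Universal Tree and Ehrenfeucht-Fra\"{\i}ss\'e Games}

In the model theory of uncountable structures, trees without branches serve
as clocks (\cite{HV}, \cite{MS}). In the game
${\cal G}_T({\mathfrak A},{\mathfrak B})$ the non-isomorphism player picks
elements of either structure, and the isomorphism player must answer so as to
maintain a partial isomorphism. With each move the non-isomorphism player
must also climb higher in $T$. Whoever cannot move loses. The clock $T$ is a
{\em universal non-equivalence tree} for a structure ${\mathfrak A}$ of size
$\aleph_1$ if the non-isomorphism player has a winning strategy against every
${\mathfrak B}\not\cong{\mathfrak A}$ of size $\aleph_1$. A maximal tree
replaces all Aronszajn clocks by a single one.

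\begin{theorem}
Suppose $U$ is maximal and $T$ is Aronszajn. If the non-isomorphism player
has a winning strategy in ${\cal G}_T({\mathfrak A},{\mathfrak B})$, then he
has one in ${\cal G}_U({\mathfrak A},{\mathfrak B})$. If the isomorphism
player has a winning strategy in ${\cal G}_U({\mathfrak A},{\mathfrak B})$,
then she has one in ${\cal G}_T({\mathfrak A},{\mathfrak B})$. In particular,
$U$ is a universal non-equivalence tree for every structure which has an
Aronszajn one.
\end{theorem}

\proof Fix a strictly increasing $f\colon T\to U$. In both cases the strategy
is transferred by replacing each move $t$ in $T$ by $f(t)$. \fin

\section{Forcing an Embedding}

A tree is {\em normal} if every node has infinitely many immediate successors
and has extensions on all higher levels. Let
$\F=\langle W_i\colon i\in I\rangle$, $I\se\omega_2$, be a family of normal
trees. We regard them as disjoint, so that a node carries its index with it.
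A {\em tuple} is a finite list of distinct nodes of these trees, all of the
same length. Tuples are restricted and extended coordinatewise. For a tuple
$a$, let $R_a$ be the product of the cones above its members, viewed as a
forcing. The tuples extending $a$ form a dense subset of $R_a$, which we call
a {\em derived tree}. The family is {\em independent} if the derived tree of
every nonempty tuple is Suslin.

We will use Shelah's $\aleph_2$-p.i.c.\ (\cite[VIII.2]{Sh}), and will verify
it in the following slightly stronger form. Let $\theta$ be large, let
$N_0,N_1\prec H(\theta)$ be countable and contain $Q$, and let
$h\colon N_0\to N_1$ be an isomorphism with $h(Q)=Q$. Then for every
$p\in Q\cap N_0$ there is $q\le p,h(p)$ which is generic for both models and
forces that $h$ maps $G\cap N_0$ onto $G\cap N_1$.

\begin{theorem}\label{step}
Suppose $\F$ is independent, $W$ is one of its members and $S$ is an
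Aronszajn tree. There is a proper poset $Q$ with the $\aleph_2$-p.i.c.\ which
adds an embedding of $S$ into $W$, adds no branch to $S$, and keeps $\F$
without $W$ independent.
\end{theorem}

\proof Let $\pi=(\F,W,S)$, $\lambda=(2^{\aleph_1})^+$ and
$\chi=|H(\lambda)|^+$. A {\em small model} is a countable elementary submodel
of $H(\lambda)$ which contains $\pi$. A {\em guard} is a countable elementary
submodel of $H(\chi)$ which contains $\pi$. For a model $X$ of either kind,
$\delta_X=X\cap\omega_1$.

We first say what it means to compute a node of $S$ from nodes of $\F$. Let
$Y$ be a small model and $\delta=\delta_Y$. A {\em $Y$-tuple} is a tuple of
length $\delta$ from trees $W_i$ with $i\in Y$. If $a$ is a $Y$-tuple, then
$a\rest\gamma$ is a tuple in $Y$ for all large $\gamma<\delta$. Since derived
trees are Suslin, $a$ is generic over $Y$: every dense open subset of
$R_{a\rest\gamma}$ in $Y$ contains some $a\rest\beta$ with $\beta<\delta$. We
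say that $s\in S_\delta$ is {\em read from} $a$ over $Y$ if, for some such
$\gamma$, there is an $R_{a\rest\gamma}$-name $\dot b\in Y$ for a branch of
$S$ such that $a\Vdash\dot b\rest\delta=s$.

\begin{claim}\label{support}
If $s$ is read from some $Y$-tuple, then there is a least such tuple $a$
under inclusion, called the {\em support} of $s$ over $Y$. The support is
nonempty. There is $y\in Y\cap H(\omega_2)$ such that, for every small model
$Z$ with $y\in Z$ and $\delta_Z\le\delta_Y$, the support of $s\rest\delta_Z$
over $Z$ is $a\rest\delta_Z$.
\end{claim}

Suppose $s$ is read from $a$ by $\dot b$ and from $a'$ by $\dot b'$. The
$Y$-tuple $a\cup a'$ is generic over $Y$ and forces that the two branches
agree below $\delta$. So it forces that they are equal. By the product lemma
the branch then lies in the extension generated by the coordinates in
$a\cap a'$. By elementarity it has a name in $Y$ for that forcing, so $s$ is
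read from $a\cap a'$. Nothing is read from the empty tuple, since $S$ has no
branch.

Now let $a$ be the support and $\dot b$ a nice name which reads $s$. By
minimality and genericity, some $a\rest\gamma$ with $\gamma<\delta$ forces
that $\dot b$ is not in the extension generated by any proper subset of the
coordinates. Let $y=(\gamma,a\rest\gamma,\dot b)$ and let $Z$ be as in the
claim. Then $a\rest\delta_Z$ is generic over $Z$, so it decides
$\dot b\rest\delta_Z$, and the value must be $s\rest\delta_Z$. If
$s\rest\delta_Z$ were read over $Z$ from a proper subset of $a\rest\delta_Z$
by $\dot b'$, then as above $a\rest\delta_Z$ would force $\dot b=\dot b'$.
This contradicts the choice of $\gamma$. \fin

Let $\sigma_Y(s)$ be the set of those members of the support of $s$ which lie
in $W$. If $s$ has no support over $Y$, let $\sigma_Y(s)=\emptyset$.

A node with no support may still have predecessors which have supports over
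smaller models. We next take a limit of these supports. Let $X$ be a guard
and $\delta=\delta_X$. A set of small models in $X$ is {\em cofinal} if every
element of $X\cap H(\lambda)$ belongs to one of them. Consider pairs $(s,a)$,
where $s\in S_\delta$ and $a$ is a nonempty finite subset of the $\delta$th
level of $W$. A small model $Y\in X$ {\em satisfies} $(s,a)$ if
$\sigma_Y(s\rest\delta_Y)=a\rest\delta_Y$. A set of pairs is
{\em consistent} if each of its finite subsets is satisfied by a cofinal set
of small models in $X$. Notice that a consistent set is a partial function.

Two guards have the same {\em type} if there is an $\in$-isomorphism between
them which fixes $\pi$. We identify a type with the transitive collapse of
$(X,\pi)$. Isomorphisms fix hereditarily countable sets, such as $\delta_Y$
and $\sigma_Y$ for $Y\in X$. So consistency depends only on the type of $X$.
For each type choose a maximal consistent set. Put $\Phi_X(s)=a$ if $(s,a)$
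belongs to it, and $\Phi_X(s)=\emptyset$ if there is no such $a$. The
following is immediate from maximality and consistency. In it $a$ may be
empty.
\begin{itemize}
\item[$(*)$] If there is $x\in X\cap H(\lambda)$ such that
$\sigma_Y(s\rest\delta_Y)=a\rest\delta_Y$ for all small models $Y\in X$
containing $x$, then $\Phi_X(s)=a$.
\end{itemize}

The poset $Q$ consists of the triples $p=(f,\varphi,\C)$ with the following
properties.
\begin{enumerate}
\item $\C$ is a finite nonempty set of finite $\in$-chains of guards, called
{\em columns}, all with the same sequence of types. The ordinals $\delta_X$
for $X$ in a column are the {\em heights} of $p$. For a height
$\delta=\delta_X$ we write $\Phi_\delta$ for $\Phi_X$.
\item $\varphi$ is a finite subset of a strictly increasing function from
$\omega_1$ to $\omega_1$. Also $\varphi(0)=0$, and $\varphi(\delta)=\delta$
for every height $\delta$.
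\item $f$ is a finite partial function from $S$ to $W$ whose domain contains
the root. For all $s,t\in\dom f$ we have $\Delta(s,t)\in\dom\varphi$ and
$$\Delta(f(s),f(t))=\varphi(\Delta(s,t)).$$
\item For each height $\delta$ let
$$f_\delta=\{(s\rest\delta,f(s)\rest\delta)\colon s\in\dom f,\
\ell(s)\ge\delta\}.$$
By 2 and 3 this is a one-one function. We require that it can be listed as
$\langle(s_i,u_i)\colon i<n\rangle$ so that for all $i$,
$$\Phi_\delta(s_i)\se\{u_j\colon j<n\}\quad\mbox{implies}\quad
\Phi_\delta(s_i)\se\{u_j\colon j<i\}.$$
\end{enumerate}
A condition $(f',\varphi',\C')$ extends $(f,\varphi,\C)$ if $f\se f'$,
$\varphi\se\varphi'$, and every column in $\C$ is a subsequence of a column
in $\C'$. We regard $\pi$ and the choice of the functions $\Phi_X$ as part of
$Q$, so a model which contains $Q$ contains them as well.

Call a node $v$ of $W$ {\em fresh for} $p$ if it is not an initial segment of
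any node in the range of $f$, or in any of the sets
$\Phi_\delta(t\rest\delta)$, where $\delta$ is a height, $t\in\dom f$ and
$\ell(t)\ge\delta$. All but finitely many immediate successors of a given
node are fresh.

\begin{claim}\label{extend}
For each $s\in S$, the conditions with $s\in\dom f$ are dense.
\end{claim}

Let $\alpha$ be the largest value of $\Delta(s,t)$ for $t\in\dom f$, and
suppose it is attained at $t_0$. Extend $\varphi$ so that $\alpha$ and
$\ell(s)$ are in its domain. If $\alpha=\ell(s)$, put
$f(s)=f(t_0)\rest\varphi(\alpha)$. Otherwise choose a fresh immediate
successor $v$ of $f(t_0)\rest\varphi(\alpha)$ which is also not below any
member of the sets $\Phi_\delta(s\rest\delta)$. Let $f(s)$ be an extension of
$v$ of length $\varphi(\ell(s))$. For $t$ in the old domain,
$$\Delta(s,t)=\min(\alpha,\Delta(t_0,t)),\qquad
\Delta(f(s),f(t))=\min(\varphi(\alpha),\Delta(f(t_0),f(t))),$$
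so property 3 holds. The function $f_\delta$ changes only if
$\alpha<\delta\le\ell(s)$. In that case $f(s)\rest\delta$ is in none of the
relevant sets $\Phi_\delta(\cdot)$, and we list the new pair last. \fin

By property 3, the union of the generic functions $f$ is an embedding of $S$
into $W$. The other assertions of the theorem depend on the next claim.

\begin{claim}\label{amalg}
Let $N\prec H(\theta)$ be countable with $Q\in N$, and let
$X=N\cap H(\chi)$ and $\delta=\delta_X$. Suppose $q=(f,\varphi,\C)$ has $X$
in one of its columns, and $s^*\in\dom f$ has length $\delta$. Let $r$ be a
tuple of length $\delta$, possibly empty, from trees $W_i$ other than $W$
with $i\in N$. Suppose $E\in N$ is a set of triples and $(q,r^+,s^*)\in E$,
where $r^+$ extends $r$. Then there is $(q',r',s')\in E\cap N$ such that $q'$
is compatible with $q$ and $r$ extends $r'$. If $r$ is empty, we can also
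make $s'$ incomparable with $s^*$.
\end{claim}

We may assume that $E$ is closed under strengthening the first coordinate.
Each column of $q$ consists of a lower part $L$, a guard $X^\dagger$ of height
$\delta$, and an upper part. Let $L^X\in X$ be the image of $L$ under the
isomorphism from $X^\dagger$ to $X$. It is a chain of guards with the same
types as $L$. Strengthen $q$ by adding, for each $L$, a column through $X$
whose lower part is $L^X$.

List $f_\delta$ as $\langle(s_i,u_i)\colon i<n\rangle$ according to property
4, and let $s^*=s_k$. Fix $\gamma_0<\delta$ which is above the domain and
range of $\varphi\rest\delta$, and at which the members of $r$ are already
distinct. Then the nodes $s_i\rest\gamma_0$ are distinct, and so are the
nodes $u_i\rest\gamma_0$.

\smallskip
{\em Step 1: passing to a small model.}
By maximality there are a finite subset $F$ of the consistent set chosen for
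$X$, and $x_0\in X\cap H(\lambda)$, with the following property. No small
model in $X$ which contains $x_0$ and satisfies $F$ satisfies a pair
$(s_i,a)$ with $a\se\{u_j\colon j<n\}$ and $a\ne\Phi_X(s_i)$. Let $m$ be the
largest number such that a cofinal set of small models $Y\in X$ satisfy $F$
and have $\sigma_Y(s_i\rest\delta_Y)\ne\emptyset$ for at least $m$ values of
$i$. Enlarge $x_0$ so that no small model in $X$ which contains $x_0$ and
satisfies $F$ has this for more than $m$ values.

A {\em copy} consists of a triple $(q',r',s')\in E$, where
$q'=(f',\varphi',\C')$, a height $\delta'$ of $q'$, and a listing
$\langle(s'_i,u'_i)\colon i<n\rangle$ of $f'_{\delta'}$, such that:
\begin{itemize}
\item $s'=s'_k$, and $r'$ is a tuple of length at least $\delta'$ from the
same trees as $r$;
\item the restrictions of $f'$, $\varphi'$ and the sequence of types to
lengths and heights below $\delta'$ are equal to the corresponding
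restrictions for $q$ below $\delta$;
\item each $L^X$ is the initial part of a column of $q'$.
\end{itemize}
For $y\in H(\omega_2)$, it is a {\em $y$-copy} if in some column of $q'$ all
guards of height at least $\delta'$ contain $x_0$ and $y$. The {\em code} of a
copy consists of $f'$, $\varphi'$, $\delta'$, the listing, the nodes of $r'$
without their indices, and the heights of $q'$ with their functions $\Phi$.
A code $z$ is hereditarily countable, and we write $f^z$, $\delta^z$, $s^z_i$
and so on for its parts. Freshness depends only on the code.

Let $\Z$ be the set of pairs $(y,z)$ such that $z$ is the code of a $y$-copy.
Since levels are countable, all the parameters in this definition are in $N$.
Also $|\Z|\le2^{\aleph_1}$. Hence $\Z\in X\cap H(\lambda)$. Notice that
$(q,r^+,s^*)$ itself gives a $y$-copy for every $y\in X\cap H(\omega_2)$.

Choose a small model $Y\in X$ which contains $x_0$, $\gamma_0$, $\Z$ and the
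indices of $r$, satisfies $F$, and has
$\sigma_Y(s_i\rest\delta_Y)\ne\emptyset$ for exactly $m$ values of $i$. Let
$\eta=\delta_Y$, and write $\bar s_i$, $\bar u_i$, $\bar r$ for restrictions
to $\eta$. By the choice of $F$ and $x_0$, and by property 4,
\begin{equation}\label{order}
\sigma_Y(\bar s_i)\se\{\bar u_j\colon j<n\}\quad\mbox{implies}\quad
\sigma_Y(\bar s_i)\se\{\bar u_j\colon j<i\}.
\end{equation}
Let $y\in Y\cap H(\omega_2)$ list the objects given by Claim~\ref{support}
for those $\bar s_i$ which have a support, and for the restrictions to $\eta$
of the nodes of $S$ mentioned in $F$.

Consider a small model $Z\in X$ which contains $x_0$ and $y$ and has
$\delta_Z<\eta$. It satisfies $F$, and
$\sigma_Z(s_i\rest\delta_Z)=\sigma_Y(\bar s_i)\rest\delta_Z$ for the $m$
values of $i$ for which the right side is nonempty. By the choice of $x_0$,
the same equation holds for the other $i$. Now $(*)$ gives the following.
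Suppose $q'$ comes from a $y$-copy in $N$ whose heights are all below $\eta$.
Then for each height $\varepsilon\ge\delta'$ of $q'$,
\begin{equation}\label{control}
\Phi_\varepsilon(s_i\rest\varepsilon)=\sigma_Y(\bar s_i)\rest\varepsilon
\qquad(i<n).
\end{equation}

\smallskip
{\em Step 2: splitting off the nodes which cannot be computed.}
Let $A$ be the $Y$-tuple made up of the $\bar u_i$ and $\bar r$. Call $i$
{\em determined} if $\bar s_i$ is read from $A$ over $Y$, and {\em free}
otherwise. For determined $i$, let $\dot b_i$ be the name in $y$ which reads
$\bar s_i$ from its support. By (\ref{order}), this name involves only the
coordinates of $\bar r$ and the coordinates $\bar u_j$ with $j<i$.

Choose $\gamma$ with $\gamma_0<\gamma<\eta$, above the levels recorded in $y$,
such that distinct nodes in $A\cup\bigcup_i\sigma_Y(\bar s_i)$ have distinct
restrictions to $\gamma$. Let $R=R_{A\rest\gamma}$. For a code $z$, let $A^z$
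be made up of the $u^z_i$ and $r^z$. Let $\Gamma\in Y$ be the set of codes $z$
of $y$-copies such that $\delta^z>\gamma$, $A^z\rest\gamma=A\rest\gamma$, and
$s^z_i\rest\gamma=s_i\rest\gamma$ for all $i$. The code of $q$ is in
$\Gamma$.

We show that there are $\beta<\eta$ and, for free $i$, nodes
$\hat s_i\in S\cap Y$ incomparable with $s_i\rest\beta$, such that:
\begin{itemize}
\item[$(\dagger)$] for every tuple $x$ extending $A\rest\beta$ there is
$z\in\Gamma$ such that $\delta^z>\ell(x)$, $A^z$ extends $x$, and
$\hat s_i\se s^z_i$ for all free $i$.
\end{itemize}
Let $H$ be $R$-generic with $A\in H$, so that
$Y[H]\cap\omega_1=\eta$. In $V[H]$ let $\Gamma^*$ be the set of sequences
$\langle\hat s_i\colon i\mbox{ free}\rangle$ with the following property: for
every $\xi\in[\gamma,\omega_1)$ there is $z\in\Gamma$ with $\delta^z>\xi$,
$A^z\rest\xi\in H$ and $\hat s_i\se s^z_i$ for all free $i$. Then
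$\Gamma^*\in Y[H]$. For each $\zeta<\eta$ the sequence
$\langle s_i\rest\zeta\rangle$ is in $\Gamma^*$. Indeed the code of $q$ is a
witness for every $\xi<\eta$, and elementarity does the rest.

Suppose that each member of $\Gamma^*\cap Y[H]$ has a coordinate with
$\hat s_i\se s_i$. By elementarity, for every finite subset of $\Gamma^*$
there are chains $b_i\se S$ such that each member of the subset has a
coordinate with $\hat s_i\in b_i$. By compactness of the space of chains there
are chains $b_i$ which do this for all of $\Gamma^*$, and we can find them in
$Y[H]$. Then for some free $i$ we have $s_i\rest\zeta\in b_i$ for unboundedly
many $\zeta<\eta$. So $b_i$ is uncountable and gives a branch in $Y[H]$ which
extends $\bar s_i$. This means that $\bar s_i$ is read from $A$, which is a
contradiction.

Hence some $\langle\hat s_i\rangle\in\Gamma^*\cap Y[H]$ has every $\hat s_i$
incomparable with $s_i$. For all large $\beta<\eta$, the tuple $A\rest\beta$
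forces that this sequence is in $\Gamma^*$, and this gives $(\dagger)$. We
take $\beta\ge\gamma+\gamma$ so large that $A\rest\beta$ also decides
$\dot b_i\rest\gamma$ for all determined $i$. Put $e_i=s_i\rest\beta$ for free
$i$.

\smallskip
{\em Step 3: choosing the copy.}
Let $D\in Y$ be the set of tuples $x^*$ extending $A\rest\beta$ for which
there are $z\in\Gamma$, a finite $\psi\supseteq\varphi^z$ contained in a
strictly increasing function on $\omega_1$, and nodes $e_i\in S$ for
determined $i$, such that:
\begin{itemize}
\item[(a)] the $r$-coordinates of $x^*$ extend $r^z$, and
$x^*\Vdash e_i\se\dot b_i$ for determined $i$;
\item[(b)] for all $i<n$, $e_i$ is not an initial segment of a node in
$\dom f^z$, and if $r$ is empty then $e_i$ is incomparable with $s^z_i$;
\item[(c)] for all $i<n$, if $\alpha_i$ is the largest value of
$\Delta(e_i,t)$ for $t\in\dom f^z$, attained at $t_i$, then
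$\alpha_i\in\dom\psi$, and the $u_i$-coordinate of $x^*$ extends an immediate
successor $v_i$ of $f^z(t_i)\rest\psi(\alpha_i)$ which is fresh for $z$.
\end{itemize}
We check that $D$ is dense among the tuples extending $A\rest\beta$. Given
such a tuple $x$, take $z$ from $(\dagger)$. Begin with
$\psi=\varphi^z\cup\{(\gamma,\ell(x))\}$. This is contained in a strictly
increasing function, because $\varphi^z\rest\delta^z$ lies below $\gamma$,
$\gamma+\gamma\le\ell(x)<\delta^z$, and $\delta^z$ is additively
indecomposable. Extend the $r$-coordinates of $x$ to $r^z$. Now treat
$i=0,\ldots,n-1$ in turn.

If $i$ is free, then (b) holds since $\hat s_i\se s^z_i$. If $i$ is
determined, extend the coordinates involved in $\dot b_i$ until they decide an
initial segment $e_i$ of $\dot b_i$ which has length greater than $\gamma$
and is not below any node in $\dom f^z$. This does not touch the
$u_j$-coordinates for $j\ge i$.

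In either case $e_i$ agrees with $s^z_i$ up to $\gamma$. So
$\alpha_i\ge\gamma$, $t_i$ extends $s^z_i$, and $f^z(t_i)$ extends $u^z_i$.
Extend $\psi$ to $\alpha_i$. Since $\psi(\alpha_i)\ge\ell(x)$, the node
$f^z(t_i)\rest\psi(\alpha_i)$ extends the $u_i$-coordinate of $x$. Replace
that coordinate by a fresh immediate successor $v_i$ of this node.

When $r$ is empty we do this so that all coordinates keep length less than
$\delta^z$. There is a guard of height $\delta^z$ which contains $y$. For
determined $i$, the branch $\dot b_i$ is forced to be new. So inside this
guard we can find two extensions of the relevant coordinates which decide
incomparable initial segments of $\dot b_i$. One of these is incomparable with
$s^z_i$, and we use it as $e_i$. Then $\alpha_i<\delta^z$, as is also true for
free $i$. Thus $\psi(\alpha_i)<\delta^z$ and the induction continues.

At the end, extend all coordinates to a common length. The result is in $D$.

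Since $A$ is generic over $Y$, it extends some $x^*\in D\cap Y$. Choose the
witnesses $z$, $\psi$, $e_i$, $v_i$ in $Y$. All ordinals occurring in $z$ and
$\psi$ are then below $\eta$. By the elementarity of $N$ there is a $y$-copy
in $N$ with code $z$. Let $(q',r',s')$ be its triple, with
$q'=(f',\varphi',\C')$. We have $e_i\se s_i$ and $v_i\se u_i$ for all $i$, and
$r$ extends $r'$. If $r$ is empty, then $s'=s^z_k$ is incomparable with
$s^*=s_k$.

\smallskip
{\em Step 4: a common extension.}
We take $f\cup f'$ and $\varphi\cup\psi$, with two kinds of columns. First,
each column of $q'$ is continued by the part, from $X$ on, of a column of $q$
through $X$. Second, consider a column of $q$ with lower part $L$ and guard
$X^\dagger$ at height $\delta$. Choose a column of $q'$ which begins with
$L^X$, map it by the isomorphism from $X$ to $X^\dagger$, and put the image in
place of $L$. All these columns have the same sequence of types, and they
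include the columns of $q$ and of $q'$ as subsequences. So property 1 holds.
Property 2 holds since $\varphi\rest\delta\se\psi$, $\psi$ lies below
$\delta$, and $\delta$ is additively indecomposable.

For property 3, the nodes in $\dom f$ of length less than $\delta$ are already
in $\dom f'$, with the same images. Suppose $s\in\dom f$ extends $s_i$ and
$t\in\dom f'$. By (b) and (c),
$$\Delta(s,t)=\min(\alpha_i,\Delta(t_i,t)),\qquad
\Delta(f(s),f'(t))=\min(\psi(\alpha_i),\Delta(f'(t_i),f'(t))).$$
So the second ordinal is the image of the first under $\psi$.

It remains to check property 4. At the heights of $q$, the union gives the
same function as $f$ does. For heights at least $\delta$ this is because $f'$
lies below $\delta$. For smaller heights it is because each pair in $f'$
agrees up to $\gamma$ with a pair in $f$. So let $\varepsilon\ge\delta^z$ be a
height of $q'$. If $\alpha_i\ge\varepsilon$, then
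$(s_i\rest\varepsilon,u_i\rest\varepsilon)$ is already in $f'_\varepsilon$.
The remaining $i$ give new pairs. List $f'_\varepsilon$ first, in an order
given by property 4 for $q'$, and then the new pairs in the order of their
indices $i$.

For a pair $(t,w)\in f'_\varepsilon$, the set $\Phi_\varepsilon(t)$ contains
none of the new values $u_i\rest\varepsilon$, because $v_i$ is fresh. So the
requirement for this pair is unchanged. For a new pair with index $i$, the set
in question is $\sigma_Y(\bar s_i)\rest\varepsilon$, by (\ref{control}).
Suppose it is contained in the range of $(f\cup f')_\varepsilon$. Every node
in that range agrees up to $\gamma$ with some $\bar u_j$. By the choice of
$\gamma$ it follows that $\sigma_Y(\bar s_i)\se\{\bar u_j\colon j<n\}$. By
(\ref{order}), only $j<i$ occur. For such $j$ the node $u_j\rest\varepsilon$
is either a value of $f'_\varepsilon$ or the value of an earlier new pair. So
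property 4 holds. \fin

\begin{claim}
The poset $Q$ is proper, adds no branch to $S$, and keeps $\F$ without $W$
independent.
\end{claim}

Let $N$, $X$ and $\delta$ be as in Claim~\ref{amalg}. Any $p\in Q\cap N$ has
an extension $p^X$, obtained by putting $X$ on top of each column and adding
$(\delta,\delta)$ to $\varphi$. By Claim~\ref{extend} we can always arrange
that a given node of length $\delta$ is in the domain of a condition.

Any condition with $X$ in a column is $(N,Q)$-generic. To see this, extend it
to a condition $q$ in a given dense open set from $N$, and apply
Claim~\ref{amalg} with $r$ empty to the triples whose first coordinate is in
that set. So $Q$ is proper.

Suppose $p$ forces that $\dot b\in N$ is a branch of $S$. Take $q\le p^X$
which forces $\dot b\rest\delta=s^*$ and has $s^*$ in its domain. Apply
Claim~\ref{amalg} to the triples $(q',\emptyset,s')$ with
$q'\Vdash s'\se\dot b$. We obtain compatible conditions which force
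incomparable nodes into $\dot b$. This is absurd.

Finally let $R\in N$ be a derived tree which does not involve $W$, and let
$\dot D\in N$ name a dense open subset of $R$. Let $r$ be any node of $R$ of
length $\delta$. Any extension of $p^X$ has a further extension $q$ which
forces some $r^+$ extending $r$ into $\dot D$. By Claim~\ref{amalg}, some $q'$
compatible with $q$ forces an initial segment of $r$ into $\dot D$. So $p^X$
forces that the whole $\delta$th level of $R$ is in $\dot D$. Hence $R$
remains Suslin. \fin

\begin{claim}
The poset $Q$ has the $\aleph_2$-p.i.c.
\end{claim}

Let $N_0$, $N_1$, $h$ and $p=(f,\varphi,\C)$ be given. The guards
$X_0=N_0\cap H(\chi)$ and $X_1=N_1\cap H(\chi)$ have the same type. Let
$\delta$ be their height. The condition $h(p)$ has the same $f$ and $\varphi$
as $p$. Let $q$ consist of $f$, $\varphi\cup\{(\delta,\delta)\}$, and the
columns $C^\frown X_0$ and $h(C)^\frown X_1$ for $C\in\C$. Then $q$ extends
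$p$ and $h(p)$, and it is generic for both models.

By symmetry it is enough to show that if $q_1\le q$ and $q_1\le p_1\in N_0$,
then $q_1$ is compatible with $h(p_1)$. The sequence $\tau$ of types of $q_1$
below $\delta$ is hereditarily countable and belongs to a guard isomorphic to
$X_0$. So $\tau\in N_0$. Each column $C$ of $p_1$ is a subsequence of a chain
of guards with types $\tau$. By elementarity there is such a chain $L$ in
$N_0$. Add to $q_1$ a column through $X_1$ whose lower part is $h(L)$. When
this has been done for every $C$, we have a common extension of $q_1$ and
$h(p_1)$. This proves the claim, and with it Theorem~\ref{step}. \fin

\section{Independence Results}

By Todor\v{c}evi\'c's theorem it is consistent that there is no maximal
Aronszajn tree. For the other direction we need three known facts about a
countable support iteration $\langle P_j,\dot Q_j\rangle$ of proper posets.
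\begin{itemize}
\item[(I)] If each iterand preserves a given Suslin tree, then so does the
iteration (\cite{Mi}).
\item[(II)] If $j$ is a limit ordinal and a given Aronszajn tree has no branch
after forcing with any $P_i$, $i<j$, then it has none after forcing with
$P_j$ (\cite{AS2}).
\item[(III)] If CH holds, the length is at most $\omega_2$, and each iterand
has the $\aleph_2$-p.i.c., then the iteration has the $\aleph_2$-c.c.\
(\cite[VIII.2]{Sh}).
\end{itemize}

\begin{theorem}\label{main}
If ZFC is consistent, then it is consistent with ZFC that there is a universal
Aronszajn tree.
\end{theorem}

\proof Start with a model of GCH. We first force the tree.

\begin{claim}
There is a generic extension $V_0$, satisfying GCH, in which some Aronszajn
tree $U$ has an independent family
$\langle W_i\colon i<\omega_2\rangle$ of normal subtrees.
\end{claim}

A condition consists of an ordinal $\alpha<\omega_1$, a countable set
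$I\se\omega_2$, and countable subsets $u$ and $w_i\se u$ ($i\in I$) of
${}^{\le\alpha}\omega$. Each of these subsets is nonempty and closed under
initial segments. In each of them every node extends to a node of length
$\alpha$, and every shorter node has infinitely many immediate successors. A
stronger condition enlarges $I$ and end-extends $u$ and the $w_i$.

A new index can be added by putting $w_i=u$, and a new top level by adding all
immediate successors. The poset is $\sigma$-closed, since at a limit we can
add a cofinal chain through each node of each tree. By CH and the
$\Delta$-system lemma it has the $\aleph_2$-c.c., and it has size $\aleph_2$.
So it preserves cardinals and GCH. Let $U$ and the $W_i$ be the generic trees.

Let $N\prec H(\theta)$ be countable and let $\delta=N\cap\omega_1$. Take a
decreasing $N$-generic sequence below a given condition in $N$. Its union
gives trees $u^*$ and $w^*_i$ ($i\in N\cap\omega_2$) of height $\delta$. The
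sequence decides the part below $\delta$ of each name in $N$ for a branch of
$U$, and of each name in $N$ for a dense open subset of a derived tree. In the
second case the result is dense in the corresponding product of cones of the
$w^*_i$.

Through each node of $u^*$ and of each $w^*_i$ choose a cofinal chain in that
tree. Do this generically for the finite support product of all these cones,
meeting countably many dense sets. We can then ensure that no chosen chain is
one of the decided branches, and that each finite set of chosen chains meets
every decided dense set to which it is relevant. Use the chains chosen in
$w^*_i$ as the top level of $w_i$, and all the chains as the top level of $u$.
The resulting condition forces that no name in $N$ gives a branch of $U$. It
also forces that every named dense open subset of a derived tree contains the
$\delta$th level of that tree. \fin

Work in $V_0$. We define a countable support iteration
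$\langle P_j,\dot Q_j\colon j<\omega_2\rangle$. At stage $j$ a bookkeeping
device gives a name for a tree $T$. If $T$ is Aronszajn at that stage, let $S$
consist of a root with a copy of $U$ and a copy of $T$ above it. Otherwise let
$S=U$. Let $Q_j$ be the poset given by Theorem~\ref{step} for $S$, the tree
$W_j$ and the family $\langle W_i\colon j\le i<\omega_2\rangle$.

This makes sense because, by induction on $j$, after forcing with $P_j$ the
tree $U$ is Aronszajn and the family $\langle W_i\colon i\ge j\rangle$ is
independent. At successor stages this follows from Theorem~\ref{step}, since
$S$ contains a copy of $U$. At limit stages it follows from (I) and (II). So
$P=P_{\omega_2}$ is proper, has the $\aleph_2$-c.c.\ by (III), and keeps $U$
Aronszajn.

The posets $Q_j$ are large, and there may be more than $\aleph_2$ trees to
deal with. We therefore treat only $\aleph_2$ of them and pass to a submodel.
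Let $\theta=\beth_{\omega_3}^+$, so that all the $P_j$ will lie in
$H(\theta)$. Along with the iteration choose an increasing sequence of models
$M_j\prec H(\theta)$ of size $\aleph_2$, closed under $\omega_1$-sequences,
with $P_j\in M_j$. Arrange the bookkeeping so that each $P_j$-name for a tree
in $M_j$ is treated at some stage $k\ge j$. Let
$M=\bigcup_{j<\omega_2}M_j$.

Then $P\cap M$ is a complete suborder of $P$. Indeed, compatibility is the
same in the two posets, by elementarity. So a maximal antichain of $P\cap M$
has size at most $\aleph_1$. It therefore belongs to $M$ and is contained in
some $P_j$. By elementarity it is maximal in $P_j$, and hence in $P$.

Let $G$ be $P$-generic over $V_0$ and let $V_1=V_0[G\cap M]$. The tree $U$ is
Aronszajn in $V_1$, since it is so in $V_0[G]$. Suppose $T$ is an Aronszajn
tree in $V_1$. It is coded by a subset of $\omega_1$, which has a nice name in
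some $M_j$. We may take this to be a $P_j$-name. So $T$ is treated at some
stage $k$.

A nice name in $M$ for a subset of $\omega_1$ has size at most $\aleph_1$, so
it is contained in $M$ and its value lies in $V_1$. If $T$ had a branch after
forcing with $P_k$, then by elementarity a code for some branch would have
such a name, and $T$ would have a branch in $V_1$. So $T$ is Aronszajn at
stage $k$, and $Q_k$ adds an embedding of $T$ into $W_k\se U$. By the same
argument, some embedding of $T$ into $U$ lies in $V_1$. Hence $U$ is universal
in $V_1$. \fin

Each $Q_j$ adds a real, so CH fails in this model. Whether a maximal Aronszajn
tree is consistent with CH is left open. The proof also says nothing about
embedding wide trees in $U$, since the countability of the levels of $S$ was
needed to put the lower part of a condition into $N$.

\end{document}
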